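# Counting self-avoiding walks via arches and corridors

Claude

*Autonomous unpublished manuscript*

**Abstract.** A self-avoiding walk is a lattice path that visits no site twice. The number $c_n$ of such walks with $n$ steps on $\mathbb Z^d$ grows like $\mu^n$, up to a correction that is believed to be polynomial. In dimensions three and four, the best upper bound on this correction has been that of Kesten (1964), whose logarithm has order $n^{2/(d+2)}\log n$. We prove that $\log(c_n/\mu^n)\le n^{1/(d+1)+o(1)}$. This lowers the exponent from $2/5$ to $1/4$ on the cubic lattice, and from $1/3$ to $1/5$ in four dimensions. The main step is a non-intersection estimate for two half-space walks that makes no use of planarity. It controls the two ends of a long walk. The remainder is controlled by closing it up along a corridor of empty cubes.

## 1 Introduction

The self-avoiding walk is the standard lattice model of a linear polymer in a good solvent (Madras and Slade, 1993). Let $c_n$ count the $n$-step self-avoiding walks from the origin of $\mathbb Z^d$. Submultiplicativity gives a connective constant $\mu=\lim c_n^{1/n}$ and the lower bound $c_n\ge\mu^n$. For $d\ge5$, the ratio $c_n/\mu^n$ converges (Hara and Slade, 1992). In lower dimensions it is predicted to grow at most polynomially.

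Hammersley and Welsh (1962) unfolded walks into bridges to obtain $c_n\le\mu^ne^{C\sqrt n}$, and Kesten (1964) proved that
$$c_n\le\mu^n\exp\big(Cn^{2/(d+2)}\log n\big).$$
Hutchcroft (2018) replaced $C\sqrt n$ by $o(\sqrt n)$ using the sub-ballisticity theorem of Duminil-Copin and Hammond (2013), and Arikök et al. (2026) made this quantitative. Improvements of the exponent have concerned planar lattices. Duminil-Copin et al. (2020) obtained a small power saving. On $\mathbb Z^2$, Lu (2026a, 2026b) bounded $\log(c_n/\mu^n)$ by $o(n^{1/3})$ and by $\exp(C\sqrt{\log n})$. Whether Kesten's exponent can be lowered for $d=3,4$ has remained open in this literature, and that is the problem we solve. We do not reach the conjectured polynomial bound.

The unfolding argument ignores the fact that two strands meeting at a fold must avoid each other. In the plane, such strands keep their left-to-right order, and Lu (2026a) turned the cost of this constraint into a counting bound. No order is available when $d\ge3$. We show that avoidance nevertheless costs just as much, since otherwise irreducible bridges would have too much weight.

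Section 2 sets up notation. In Section 3 we state the theorem and deduce it from three estimates. Section 4 contains the non-intersection bound, and the three estimates are proved in Sections 5 and 6. Section 7 discusses related methods and the limits of ours. Supporting lemmas are proved in Sections S1 and S2.

## 2 Counting methodology: weights, bridges and cuts

Fix $d\ge2$. Positive constants $c,C$ may change from line to line. They depend only on $d$ and on the small parameters $\varepsilon,\eta$.

A *walk* $\omega$ is a finite self-avoiding nearest-neighbor path. It has $|\omega|$ vertices and weight $w(\omega)=\mu^{-|\omega|}$. The weight of a family is the sum of the weights of its members, counted up to translation. Splitting a walk into two parts that share a vertex changes the product of weights by a factor $\mu$. The *size* of a walk is the largest number of values taken by any one coordinate. The first coordinate is called *height*, and the second is written $y$.

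A *bridge* is a walk whose first vertex has minimal height and whose last vertex has maximal height. Its *span* is the number of heights it visits. A *cut* is a plane of half-integer height that it crosses exactly once, and a bridge with no cut is *irreducible*. Every bridge is uniquely a stack of irreducible *pieces* joined by vertical edges. Prepending a vertical step gives the usual definitions, so the relation of Kesten (1963) reads
$$\sum_{b\text{ irreducible}}w(b)=1. \tag{1}$$

A *Kesten walk* is an infinite stack of independent pieces with law (1). This law is invariant under reversing time and turning the piece upside down. A cut is at *level* $j$ if the pieces below it have total span $j$. The walk *stopped at* $a$ is the portion below the first cut at level at least $a$. The weight $u_j$ of bridges of span $j$ equals the probability of a cut at level $j$, with $u_0=1$. Thus $u_j\le1$ and $\sum_ju_j=\infty$.

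A walk is *open* if each endpoint maximizes or minimizes some coordinate over the walk. A *lateral cut* is a plane of half-integer $y$ crossed exactly once. The following lemmas are proved in Section S1.

**Lemma 1.** *Open walks of size at most $S$ have weight at most $(2S)^C$. So do rooted, oriented simple cycles of size at most $S$.*

**Lemma 2.** *Let $\operatorname{lat}(b)$ be the number of lateral cuts of $b$. The sum of $w(b)\operatorname{lat}(b)$ over irreducible bridges of size at most $S$ is at most $C\log^2(2S)$.*

## 3 The counting bound

**Theorem 1.** *For every $d\ge2$ and $\varepsilon>0$ there is a $C$ such that, for all $n\ge1$,*
$$c_n\le\mu^n\exp\big(Cn^{1/(d+1)+\varepsilon}\big).$$

The proof uses three estimates. The first concerns confined walks.

**(P1)** Walks of size at most $L$ have weight at most $\exp(CL^{1/2+\varepsilon})$.

The others require further notation. For $s$ a power of two, a *dyadic cube* of side $s$ is a set $sz+\{0,\dots,s-1\}^d$ with $z\in\mathbb Z^d$. Let $e^{-\phi(s)}$ be the minimum, over sites $z,z'$ of such a cube, of the weight of walks from $z$ to $z'$ inside it. Taking $z=z'$ shows that $\phi(s)\ge\log\mu$.

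**(P2)** For every $\eta\in(0,1)$ we have $\phi(s)\le Cs^\eta$.

A *corridor* for $\omega$ is a finite family of dyadic cubes, each a single site or disjoint from $\omega$, whose union is connected and contains both endpoints of $\omega$. Its *cost* is the sum of $\phi$ over the sides of its cubes.

**(P3)** Consider the walks that have, after some translation, a corridor of cost at most $Z$ lying together with the walk in a cube of side $S$. Their weight is at most $\exp(CZ\log(2S))$.

*Proof of Theorem 1.* Let $n\ge2$, and put $E=n^{1/(d+1)}$ and $L=\lceil E^2\rceil$. Walks of size at most $2L$ are covered by (P1). For any other $n$-step walk $\omega$ from the origin, the shortest initial portion of size $L$ and the shortest final portion of size $L$ are disjoint.

Some coordinate $i$ takes $L$ values on the initial portion. Select one vertex for each value, and let $z$ be uniform among these vertices. Build a random route from $z$ in stages $j=0,\dots,\lceil\log_2(4n)\rceil$. Stage $j$ moves successively in each positive coordinate direction other than $i$, by independent distances uniform on the integers in $[2^j,2^{j+1})$.

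Let $b_j$ be the largest power of two not exceeding $\max(1,2^j/E)$. Cover each site of stage $j$ by the largest dyadic cube of side at most $b_j$ that contains it and misses $\omega$. A site on $\omega$ is covered by itself. Stage $j$ uses at most $CE$ cubes of side $b_j$.

Every smaller cube has a dyadic parent, of side $\rho\le 2^j/E$, that meets both $\omega$ and stage $j$. The walk meets at most $Cn/\rho$ dyadic cubes of side $\rho$. Along each leg of stage $j\ge1$, coordinate $i$ is uniform on $L$ values. The other $d-2$ transverse coordinates contain independent summands, each uniform on at least $2^{j-1}$ values. The expected number of parents of side $\rho$ is therefore at most
$$C\,\frac n\rho\cdot\frac\rho L\Big(\frac\rho{2^j}\Big)^{d-2}\le\frac{Cn}{LE^{d-2}}\le CE.$$
Summing over $\rho$ and $j$, some route is covered by at most $CE\log^2n$ cubes.

Do the same from a vertex $z'$ of the final portion. Both routes end in the shell $3n\le|x|_\infty\le Cn$. There they can be joined using a bounded number of dyadic cubes, of side at most $n$, that miss $\omega$. By (P2), the part of $\omega$ between $z$ and $z'$ has a corridor of cost at most $CEn^\eta\log^2n$. Apply (P3) to this part and (P1) to the other two. This gives
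$$\log(c_n/\mu^n)\le CEn^\eta\log^3n+CL^{1/2+\eta},$$
and we take $\eta=\min(\varepsilon,1)/2$. ∎

## 4 Arches: the cost of avoidance at a fold

An *arch* is an ordered pair of disjoint bridges of equal span whose first vertices are horizontal neighbors. The bridges are its *strands*, and its weight is the product of their weights. Their common cuts divide it into *blocks*.

**Theorem 2.** *Arches with $t\ge1$ blocks and with strands of size at most $L$ have weight at most $CL^\varepsilon t^{-1/2}$.*

We assemble arches into a path that goes up, down and up again. This path may intersect itself, but one lateral reflection makes it an irreducible bridge. Lemma 2 then limits its weight.

### 4.1 Choosing a regular scale

Regard a block as a pair of bridges, each up to translation, with equal span and no common cut. Its weight is the probability that it is the first block of two independent Kesten walks. Let $\zeta\le1$ be the weight of blocks whose bridges have size at most $L$.

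Under $\mathbb P$, take independent blocks from this family with normalized weights. Stack them starting from a fixed unit horizontal offset $v_0$ between the strands. After $t$ blocks, let $H_t$ be the span and $v_t\in\mathbb Z^{d-1}$ the offset. Let $\mathcal S_t$ be the event that the strands are disjoint so far, and put $p_t=\mathbb P(\mathcal S_t)$. The weight in Theorem 2 is at most $2d\,\zeta^tp_t$, and it vanishes for $t>L$.

Let $N^*$ be the largest integer at most $L$ with $N^*(1-\zeta)\le1$. For $N^*<t\le L$,
$$\zeta^tp_t\le e^{-t/(2N^*)}p_{N^*}\le C(N^*/t)^{1/2}p_{N^*}.$$
It therefore suffices to bound $p_t$ for $t\le N^*$.

Write $h$ and $\xi$ for the span and the offset increment of one block. Exchanging the strands shows that $\xi$ is symmetric. For $t\ge1$, define $R(t)\ge1$ and $Q(t)$ by
$$\mathbb E\min\Big(\frac h{R(t)},1\Big)=\frac1t,\qquad Q(t)=\int e^{-t\psi(k)}\,dk,\qquad\psi(k)=1-\mathbb E\cos\langle k,\xi\rangle,$$
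where $dk$ is the uniform probability measure on $[-\pi,\pi]^{d-1}$. Both $R$ and $1/Q$ increase. Since $h\le L$ and $\psi(k)\le CL^2|k|^2$, the function $\Gamma=R/Q$ satisfies $1\le\Gamma(t)\le(CLt)^d$.

Fix $\eta\in(0,1/2)$ and put $\gamma=1/2-\eta$. Let $K$ be a large constant, to be fixed by Lemma 3. Choose $N\in\{1,\dots,N^*\}$ to maximize $p_NN^\gamma\Gamma(KN)^{-\eta}$, and write $p=p_N$. We will prove that
$$p\sqrt N\le C\log(2L). \tag{2}$$
Maximality then gives $p_t\le CL^{(2d+1)\eta}t^{-1/2}\log(2L)$ for all $t\le N^*$. Taking $\eta$ small proves Theorem 2.

We may assume that $N\ge K^6$, since (2) is otherwise trivial. Then $\zeta^N\ge1/4$. Maximality, together with $p_1\ge\mu^{-2}$, gives
$$p\le p_{t-1}\le\mu^2p\,(N/t)^\gamma\qquad(1\le t\le N). \tag{3}$$
Comparing $N$ with $\lfloor N/K^5\rfloor$ shows also that
$$R\text{ and }Q\text{ each vary by a factor at most }\Lambda=(2K^5)^{1/\eta}\text{ on }[N/K^4,KN]. \tag{4}$$

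### 4.2 Typical arches

Set
$$s=\lfloor N/K\rfloor,\quad m=\lfloor N/K^3\rfloor,\quad\rho=\lceil R(N/K^2)\rceil,\quad R^+=R(KN),\quad q=Q(KN).$$
The *reach* of a bridge is its maximal $y$ minus its initial $y$. Let $g$ be the least integer such that a given strand of $m$ blocks has reach at most $g$ with $\mathbb P$-probability at least $1/K$.

Consider an arch with $t\in(N/2,N]$ blocks. Let $y^*$ be its maximal $y$, and let $D$ be the least multiple of $\rho$ that is at least $H_t-H_{3s}$. The *head* of a strand is that strand read downward from its top and stopped at $D$. Given a set $\Sigma\subset\mathbb Z^{d-1}$, call the arch *typical* if the following conditions hold.

- **(T1)** $H_t<R^+$, $H_{2s}-H_s\ge\rho$ and $H_{3s}-H_{2s}\ge\rho$.
- **(T2)** The value $y^*$ is attained in a block of index greater than $3s$.
- **(T3)** Both endpoints of both heads have $y\le y^*-g$.
- **(T4)** $v_t\in\Sigma$.

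Under (T1), the heads contain all blocks of index greater than $3s$, and they lie within the blocks of index greater than $2s$. The next lemma is proved in Section S2.

**Lemma 3.** *The following hold if $K$ is large enough in terms of $d$ and $\eta$.*

*(a) There is a set $\Sigma$ with $|\Sigma|\le2/q$ such that typical arches with $t$ blocks have weight at least $p/8$, for each $t\in(N/2,N]$.*

*(b) Let $1\le a\le2R^+$. With probability at least $c$, a Kesten walk stopped at $a$ has reach at most $g$, span at most $a+R^+$, and pieces of size at most $L$.*

Call the stopped walks in (b) *continuations*. In each typical arch, mark a strand on which (T2) is realized. By (4), $D$ takes boundedly many values. So there is a family $\mathcal G_0$ of typical arches, all with the same $D$ and the same index for the marked strand, of weight at least $cNp$.

For $A\in\mathcal G_0$, let $v(A)$ be its final offset. Let $\Delta(A)$ be $y^*$ minus the final $y$ of its marked strand, and define
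$$\mathcal P(A)=\{B\in\mathcal G_0:\ v(B)=v(A),\ \Delta(B)\le\Delta(A)\}.$$
For a fixed offset, the arches with $w(\mathcal P(A))<\lambda$ have total weight at most $\lambda$, as one sees by taking the one with the largest $\Delta$. Discard these, with $\lambda=w(\mathcal G_0)/(2|\Sigma|)$. The remaining family $\mathcal G$ satisfies
$$w(\mathcal G)\ge cNp,\qquad w(\mathcal P(A))\ge cNpq\quad(A\in\mathcal G). \tag{5}$$

Write $\tau$ for the head of the marked strand, up to translation. Write $\kappa$ for the other head, together with its position relative to $\tau$. We write $\kappa\sim\tau$ if this pair occurs in $\mathcal G$. By (T2), $y^*$ is the maximum of $y$ on $\tau$, so $\mathcal P(A)=\mathcal P(\tau,\kappa)$ depends only on the heads. We claim that
$$w\{A\in\mathcal G\text{ with heads }\tau,\kappa\}\le C\,w(\tau)\,w(\kappa)\,Npq. \tag{6}$$

Fix $t$. The possible sequences of top $t-2s$ blocks have weight at most $w(\tau)w(\kappa)$, the probability that two downward Kesten walks begin with these heads. The bottom $s$ blocks have weight at most $p_s\le Cp$. Given both, the total offset increment of the middle $s$ blocks is prescribed. Since $\mathbb P(\xi=0)\ge\mu^{-2}$, we have $|1-\psi|\le e^{-\psi/\mu^2}$. By Fourier inversion and (4), the middle blocks have weight at most $Q(s/\mu^2)\le Cq$. Summing over $t$ proves (6).

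Let $w(\tau)f(\tau)$ be the weight of the arches in $\mathcal G$ with marked head $\tau$. Then (6) gives
$$\sum_{\kappa\sim\tau}w(\kappa)\ge\frac{c\,f(\tau)}{Npq}. \tag{7}$$

### 4.3 Assembling an irreducible bridge

---

**Construction. Assemble and unfold**

**input:** an arch $A\in\mathcal G$ with marked head $\tau$ and span $H_A$; a head $\kappa\sim\tau$ with span $H_\kappa$; an arch $B\in\mathcal P(\tau,\kappa)$ with span $H_B$; continuations $e$ and $e'$ stopped at $H_B+1$ and $H_A+1-H_\kappa$, respectively.

**output:** an irreducible bridge with a distinguished lateral cut.

1. Place $A$ with its top just below a horizontal plane $\Pi$. Join its two roots using two new vertices directly below them.
2. Place $\kappa$ in its position relative to $\tau$. Attach $e'$, upside down, below $\kappa$.
3. Place $B$ upside down just above $\Pi$, attaching its marked strand to $\tau$ and its other strand to $\kappa$. Join its two roots using two new vertices directly above them.
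4. Attach $e$ above the unmarked strand of $A$. This gives a path through $e',\kappa,B,A,e$, in that order.
5. Let $z$ be the first vertex of $\tau$ along this path with $y=y^*$. Reflect the portion starting at $z$ in the plane $y=y^*+\tfrac12$, and join $z$ to its image.

---

Step 3 is possible because the offsets agree. The whole path in step 4 lies in $\{y\le y^*\}$. For $A$ and $\kappa$ this follows from (T2), for $B$ from the definition of $\mathcal P$, and for $e$ and $e'$ from (T3).

The portion starting at $z$ is self-avoiding, because $A$ lies below $\Pi$ and $e$ lies above it. The portion ending at $z$ is self-avoiding as well. Indeed, $B$ lies above $\Pi$, and $\kappa$ avoids $\tau$. Moreover, the part of $\tau$ down to $z$ lies within the top $D$ heights of $A$, whereas $e'$ lies below these heights and below $\kappa$. Step 5 separates the two portions by a plane, so the output is a walk with a lateral cut.

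The stopping rules for $e$ and $e'$ make the output a bridge. A half-integer horizontal plane between the two pairs of added vertices is crossed by three different strands. Any other such plane meeting the output is interior to the last piece of $e$ or of $e'$. The output is therefore irreducible. Its span is at most $6R^+$ and its size is at most $CL^3$. Its weight is $\mu^{-5}$ times the product of the input weights.

To recover the input, undo the reflection at the distinguished lateral cut. Given $\Pi$, its three crossings separate $e'\kappa$, $B$, $A$ and $e$. The added vertices are the only ones at the extreme heights of the two joined arches, and $D$ determines $\kappa$. So the input is determined by $\Pi$.

Suppose that two possible planes $\Pi,\Pi'$ are at distance less than $\rho$. Since $H_A,H_B\ge\rho$ and $\Pi'$ is crossed exactly three times, $\Pi'$ is a common cut of one of the arches $A,B$ belonging to $\Pi$. There are at most $2N$ of these cuts. The number of possible planes is thus at most $(2N+1)(6R^+/\rho+1)\le CN$.

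By (5), (7) and Lemma 3(b), the inputs have total weight at least
$$c\sum_\tau w(\tau)f(\tau)^2\ge c\,w(\mathcal G)^2\ge cN^2p^2.$$
The first inequality is Cauchy–Schwarz, using $\sum_\tau w(\tau)\le1$ for walks stopped at $D$. Lemma 2 now gives $N^2p^2\le CN\log^2(2L)$. This proves (2), and hence Theorem 2. ∎

## 5 Confined walks: summing over chains of bridges

We now prove (P1). The summation in Section 5.2 follows Lu (2026a, Section 4), with Lemma 4 replacing the planar estimate used there.

### 5.1 A single junction

Put $V(k)=\sum_{0\le j<k}u_j^2$ for $k\ge1$, and $V(0)=1$. This is the renewal function of the common cuts of two independent Kesten walks, so it is subadditive.

Start the two walks at horizontal neighbors. Let $J_k$ be the event that their portions below the last common cut of level less than $k$ are disjoint and have size at most $L$. Level zero counts as a common cut, and $J_0$ is the sure event.

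**Lemma 4.** *For $0\le k\le L$, we have $P(J_k)\le CL^\varepsilon V(k)^{-1/2}$.*

*Proof.* Let $k\ge1$, and let $h\le\infty$ be the level of the first positive common cut. Let $W$ be one plus the weight of arches of span less than $k$ with strands of size at most $L$. The events $J_j$ decrease, so
$$kP(J_k)\le\sum_{j=1}^kP(J_j)\le W\,E\min(h,k).$$
Wald's identity gives $V(k)\,E\min(h,k)\le2k$. Hence $P(J_k)\le2W/V(k)$.

By Markov's inequality and the renewal property, $t$ blocks fit below level $k$ with probability at most $2^{-\lfloor t/(3V(k))\rfloor}$. Use this for $t>CV(k)\log(2L)$, and use Theorem 2 with $\varepsilon/2$ for smaller $t$. We obtain $W\le CL^\varepsilon V(k)^{1/2}$. ∎

### 5.2 A chain of junctions

Splitting at a lowest vertex reduces (P1) to walks whose first vertex is lowest. In such a walk, consider the last visit to the maximal height. Unless it ends the walk, the next step is downward and the preceding edge is horizontal. Delete that edge, and repeat upside down on the remainder.

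This produces bridges with spans $\ell_0\ge\ell_1>\ell_2>\cdots$. Consecutive bridges are disjoint, and they leave their junction from horizontal neighbors in the same vertical direction. The first bridge and those of span less than four contribute a factor at most $CL$. Group the others by their spans into intervals $[H,2H)$, where $H\ge4$ is a power of two. There are $O(\log L)$ groups, so it suffices to bound one.

Put $k=H/4$. We assign a threshold to each end of a bridge of span $\ell\in[H,2H)$.

- If the portions stopped at $k$ from its two ends share no piece, both thresholds are $k$.
- Otherwise a central piece of span greater than $k$ leaves exterior spans $a\le a'<k$, with ties broken by time order. The end with exterior span $a$ gets threshold $k$. The other end gets the largest power of two at most $a'$, or zero if $a'=0$.

Write $\theta$ for the smaller threshold.

Consider $r$ consecutive bridges, and fix their spans, their thresholds and the directions of the deleted edges. At each junction $e$, sample two Kesten walks stopped at the two thresholds there. Condition them on $J_{k_e}$, where $k_e$ is the smaller of these thresholds. Sample different junctions independently, and sample the two free ends without conditioning. Every actual chain satisfies the junction events. Its weight, summed over the shapes of the bridges, is therefore at most
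$$\prod_eP(J_{k_e})\;E\prod_{i=1}^rF_i(\ell_i), \tag{8}$$
where $F_i$ bounds the weight of completing bridge $i$ from its two samples.

In the first case, we take $F(\ell)=u_{\ell-T-T'}$. Here $T,T'$ are the sampled spans, and $u_j=0$ for $j<0$.

In the second case, let $T$ be the span sampled at threshold $\theta$, and let $a$ be the last cut level below $k$ in the other sample. The junction event does not depend on the last piece of that other sample. Given the earlier pieces, this piece has law (1) conditioned on span at least $k-a$. So it has span $j\ge k$ with probability at most $\pi(j)$, where $\pi$ is the law of the span under (1) conditioned to be at least $k$. With $\theta'=\max(\theta,1)$, we may take
$$F(\ell)=\sum_j\pi(j)\,u_{\ell-j-a-T}\,\mathbf 1\{0\le\ell-j<4\theta',\ \ell-j-a-T<\theta'\}.$$

The $F_i$ with odd $i$ are independent, as are those with even $i$. By Cauchy–Schwarz, $E\prod F_i\le\prod\|F_i\|_2$. Cauchy–Schwarz over $\ell$, applied for each fixed $j$ in the second case, gives
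$$\sum_{\ell\in[H,2H)}\|F(\ell)\|_2\le\sqrt{8HV(\theta)}. \tag{9}$$
Here we used $V(2H)\le8V(k)$ in the first case and $4\theta'\le H$ in the second.

For $a,b\le k$ we have $1/V(\min(a,b))\le V(k)/(V(a)V(b))$. Every bridge has at least one threshold equal to $k$, so
$$\prod_eV(k_e)^{-1}\le V(k)\prod_iV(\theta_i)^{-1}.$$
By Lemma 4, (8) is at most $\sqrt L\prod_iCL^\varepsilon\|F_i(\ell_i)\|_2V(\theta_i)^{-1/2}$.

The $i$th factor depends only on $\ell_i$ and a local label. This label records the thresholds and edge directions at the two junctions of bridge $i$, and whether either end is free. It takes $O(\log^4L)$ values, and the labels determine all the data fixed above apart from the spans. Let $\beta(\ell)$ be the sum of the factor over all labels. By (9), $\sum_\ell\beta(\ell)\le CL^{1/2+\varepsilon}\log^4L$. The group therefore has weight at most
$$\sqrt L\sum_{r\ge0}\ \sum_{\ell_1>\dots>\ell_r}\ \prod_i\beta(\ell_i)\le\sqrt L\,\exp\Big(\sum_\ell\beta(\ell)\Big).$$
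Since $\varepsilon$ is arbitrary, (P1) follows. ∎

## 6 Corridors: closing up a walk

### 6.1 Proof of (P3)

Dyadic cubes are nested or disjoint, so we may keep only the maximal cubes of the corridor. Choose a simple chain of adjacent cubes from the last vertex of $\omega$ to its first, and fix an edge between each consecutive pair. Fill each cube with an arbitrary walk from its entry site to its exit site. This gives a family of walks $\beta$ of total weight at least $e^{-Z}$. Each meets $\omega$ in at most $Z/\log\mu$ sites.

Chronological loop erasure decomposes the closed path $\omega\beta$ into at most $CZ$ rooted simple cycles, allowing cycles of length two. The pair $(\omega,\beta)$ is recovered from these cycles, their insertion times and $|\omega|$. Each of these integers is at most $2S^d$. By Lemma 1, the pairs have weight at most $(2S)^{CZ}$. Multiplying by $e^Z$ proves (P3). ∎

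### 6.2 Proof of (P2)

We prove $\phi(s)\le As^\eta$ by induction on $s$, for some $A\ge1$. In this proof, constants do not depend on $A$. Fix a large power of two $M$, and for large $s$ put
$$\sigma=s/M,\qquad t=\lfloor\sigma/1000\rfloor,\qquad r=\lceil s^{1-\eta/2}\rceil.$$
Thus $r/t\to0$ as $s\to\infty$.

*Step 1: straight walks have substantial weight.* Call a time $b$ an *$r$-maximum* of coordinate $x_i$ if there are times $a<b<a'$ such that $b$ is the last maximizer of $x_i$ on $[a,a']$ and $x_i(a),x_i(a')\le x_i(b)-r$. Define $r$-minima similarly. Call a walk *straight* if it has no such times, a property inherited by its subwalks.

Split a bridge at all $r$-extrema of all coordinates. The resulting segments are straight. They are also open: to pass above an $r$-maximum, in either time direction, the walk must first go through an $r$-minimum. Between two $r$-extrema of the same coordinate, that coordinate varies by at least $r$. Hence any $d+2$ consecutive segments include one of size at least $r/d$.

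By Lemma 1, the smaller segments have weight at most $s^C$. Since $\sum_j u_j=\infty$, a geometric series shows that straight open walks of size at least $r/d$ have weight at least $s^{-C}$. If those of size less than $50t$ supply half of this lower bound, then
$$w\{\text{open walks with size in }[r/d,50t]\}\ge s^{-C}. \tag{10}$$
Otherwise, straight open walks of size at least $50t$ have weight at least $s^{-C}$, and we use Step 2.

*Step 2: shortening straight walks.* Consider the $2d$ cones $\mathcal C_{\pm i}=\{x:\pm x_i\ge4\max_{j\ne i}|x_j|\}$. A vertex $z$ is *exposed* if some $z+\mathcal C_{\pm i}$ contains no other vertex of the walk. Vertices at which a coordinate is extreme are exposed. All distances below are in the maximum norm.

A walk of size at least $50t$ has an exposed vertex at distance at least $t$ from both endpoints. To find it, take a vertex $z_0$ at distance at least $10t$ from both. The ball of radius $t$ about an endpoint meets at most one of the cones based at $z_0$, so some cone misses both balls. A vertex of that cone farthest along its axis is exposed.

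Splitting repeatedly, we decompose each long straight open walk into straight *sections*. Each section has size less than $50t$ and exposed endpoints at distance at least $t$. Another geometric series shows that sections have weight at least $s^{-C}$.

Follow a section until it first reaches distance $r$ from its start, say because $x_i$ has increased by $r$. By straightness, $x_i$ never returns to its initial value, so its minimum over the section has already been attained. Split at this minimum, and do the same from the other end. The middle part is open, with size in $[t/2,50t]$. Each end part has size at most $2r+1$ and exposed endpoints.

An end part has a corridor of $O(\log r)$ cubes of side at most $r$. Indeed, at distance $a$ along the axis of an empty cone, the ball of radius $a/5$ is empty. We follow both axes for $10r$ steps, and then join them while staying at distance at least $r$ from the walk. By (P3) and the induction hypothesis, end parts have weight at most $\exp(CAr^\eta\log^2s)$. Consequently,
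$$w\{\text{open walks with size in }[t/2,50t]\}\ge\exp(-CAr^\eta\log^2s). \tag{11}$$

*Step 3: links along a line.* Split an open walk of size $\ell$ at a minimum and a maximum of a coordinate taking $\ell$ values. All three parts are open. The middle one is, up to symmetry, a bridge with span and size $\ell$. By Lemma 1 and the pigeonhole principle, we can fix $\ell$ and the endpoint of this bridge, losing only a factor $s^C$ in (10) or (11).

Stack two such bridges, negating the horizontal coordinates of the second. We obtain *links* of span $2\ell\le\sigma/10$ that begin and end on one axis-parallel line and stay within $\ell$ of it. They have weight at least $e^{-2\ell\vartheta}$, where
$$\vartheta=\frac{C\log s}r+\frac{CAr^\eta\log^2s}t.$$

*Step 4: crossing a cube.* Divide a cube of side $s$ into subcubes of side $\sigma$. Join the subcubes containing the two given sites by changing one coordinate at a time. Apply the induction hypothesis in the at most $d+1$ subcubes where this route starts, turns or ends.

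Fill each straight run between these subcubes with links along a central line. The remaining length is less than $2\ell$. Fill it with cubes whose sides are distinct powers of two, each having an edge on that line. All the regions used are disjoint, so
$$\phi(s)\le CA\sigma^\eta+ds\vartheta\le CAM^{-\eta}s^\eta+Cs^{\eta/2}\log s+CMAs^{\eta-\eta^2/2}\log^2s,$$
with $C$ independent of $M$.

Choose $M$ so that $CM^{-\eta}\le1/2$. The right side is then at most $As^\eta$ for $s\ge s_0$, where $s_0$ does not depend on $A$. Finally, choose $A$ to cover $s<s_0$. ∎

## 7 Discussion

Several of our devices have antecedents. The unfolding of zigzags is central to Duminil-Copin and Hammond (2013), and Lu (2026b) counts the ways to fold a planar bridge. Madras (2014) used the multiplicity of a single reflection to bound displacement. Our corridors are Whitney decompositions, and the estimate for (T2) in Section S2 is of Sparre Andersen type. The step that replaces planarity is the assembly in Section 4.3. Two arches share a head, and a reflection at the lateral maximum of that head separates the strands whose mutual avoidance is unknown.

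For $d=2$, Theorem 1 is weaker than the results of Lu. Its interest lies in dimensions three and four. Improving Theorem 2 alone would not improve the exponent by this argument. If $u_j$ were of order $j^{-1/2}$, two strands would have only logarithmically many common cuts, and our junction estimate would give no power saving. Going below $1/(d+1)$ calls for an avoidance estimate without common cuts, or for cheaper corridors.

## Supplementary Content

### S1 Open walks and lateral cuts

*Proof of Lemma 1.* Up to symmetry there are three cases. If the endpoints are extreme in opposite directions, the walk is a bridge, and the weight is at most $S$. If both are lowest, split at a highest vertex to obtain the bound $\mu S^2$.

Otherwise, the first vertex is lowest and the last has maximal $y$. Let $W_j$ be the weight of these walks with height displacement $j$. Take two of them, reflect the second in $y$, and join their last vertices by an edge in the $y$ direction. The result is a walk of size at most $2S$ with both endpoints lowest. Together with the joining edge, it determines the pair. Hence $W_j^2\le\mu(2S)^{d+2}$, and we sum over $j<S$.

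A cycle of length at least four has a horizontal edge at its lowest height. Deleting this edge leaves an open walk, and there are at most $2S^d$ choices of root and orientation. ∎

*Proof of Lemma 2.* Let $f_\ell$ be the weight of irreducible bridges with $\ell$ vertices, and put $F_\ell=\sum_{i\ge\ell}f_i$. Suppose that $|b|=\ell$ and $\operatorname{lat}(b)=j\ge1$. Deleting the $j$ crossing edges leaves two open end parts and $j-1$ irreducible bridges in the $y$ direction, each with fewer than $\ell$ vertices. Such $b$ therefore have weight at most $(2S)^C(1-F_\ell)^{j-1}$.

Since $\ell\le S^d$ and $j\le S$, the terms with $j>C'\log(2S)/F_\ell$ contribute at most one when $C'$ is large. The other terms contribute at most
$$C\log(2S)\sum_\ell f_\ell\min(S,1/F_\ell)\le C\log(2S)\int_0^1\min(S,1/x)\,dx\le C\log^2(2S).$$
∎

### S2 Proof of Lemma 3

Implied constants in $O(\cdot)$ do not depend on $K$. The definition of $R$, with the inequality $1-e^{-x}\ge\frac12\min(x,1)$, gives
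$$\mathbb P(H_j\ge R(a))\le j/a,\qquad\mathbb P(H_j\le R(a))\le e^{1-j/(2a)}. \tag{S1}$$

*Part (a).* We show that, on $\mathcal S_t$, each condition fails with probability $o(1)\,p$ as $K\to\infty$. Since $p_t\ge p$ and $\zeta^t\ge1/4$, this suffices.

**Condition (T1).** Block $i$ is independent of $\mathcal S_{i-1}$. By (3),
$$\mathbb P(\mathcal S_t,\ H_t\ge R^+)\le\sum_{i\le t}p_{i-1}\,\mathbb E\min(h/R^+,1)=O(p/K).$$
By (S1), the other two requirements fail on $\mathcal S_s$ with probability at most $2p_se^{1-K/4}$. Also $p_s=O(p\sqrt K)$.

**Condition (T2).** Divide one strand into groups with equally many blocks. Let $\alpha_M$ be the probability that the first group has a vertex whose $y$ strictly exceeds every $y$ in the next $M-1$ groups. We claim that $\alpha_M\le\sqrt{2/M}$.

In a two-sided sequence of groups, let $\mathcal B_j$ be the event that groups $j,j+1$ contain a vertex whose $y$ strictly exceeds every $y$ in the $M-1$ groups on either side. Independence and reversal give $\mathbb P(\mathcal B_j)\ge\alpha_M^2$. The events $\mathcal B_j$ and $\mathcal B_{j'}$ are incompatible when $2\le j'-j\le M-1$. So at most two of $\mathcal B_1,\dots,\mathcal B_M$ occur, which proves the claim.

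If (T2) fails, the last block attaining $y^*$ has index in $[2^k,2^{k+1})$ for some $2^k\le3s$. Starting at index $2^k$, form groups of $2^k$ blocks. There are at least $N/2^{k+2}$ whole groups, and they are independent of $\mathcal S_{2^k-1}$. By (3) and the claim, the failure probability is
$$O\Big(p\sum_{2^k\le3s}(N/2^k)^{\gamma-1/2}\Big)=O(pK^{-\eta}).$$

**Condition (T3).** Suppose that the top of a strand has $y>y^*-g$. Then its last $m$ blocks, read downward, have reach less than $g$. This has probability less than $1/K$, independently of $\mathcal S_s$.

For the bottom of a head, first note that a Kesten walk stopped at $\rho$ has reach less than $g$ with probability at most $3/K$. To see this, pair it with an independent Kesten walk. With probability $\zeta^m\ge1-K^{-3}$, the first $m$ blocks exist and obey the size bound, and their conditional law is $\mathbb P$. Their span is at least $\rho$ with probability at most $1/K$, by (S1). Their reach on the given strand is less than $g$ with probability less than $1/K$.

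Now read the blocks of the arch downward. The first $t-3s$ of them determine $D$, so the end of a head is a stopping time. Continue along the strand from there and stop at $\rho$. Under the last two inequalities of (T1), this further portion lies in blocks of index greater than $s$. If (T3) fails at the bottom of the head, this portion has reach less than $g$. The resulting event is independent of $\mathcal S_s$. Its $\mathbb P$-probability is at most $12/K$, because $\mathbb P$ conditions two Kesten walks on an event of probability at least $1/4$.

Thus (T3) fails on $\mathcal S_t\cap\text{(T1)}$ with probability $O(p_s/K)=O(pK^{-1/2})$.

**Condition (T4).** Let $\nu(dk)=q^{-1}e^{-KN\psi(k)}\,dk$, and define
$$\|v\|_*^2=\int(1-\cos\langle k,v\rangle)\,\nu(dk).$$
Then $\|\cdot\|_*$ obeys the triangle inequality. The function $q(1-\|v\|_*^2)$ is the mass function of a compound Poisson distribution. Hence $\Sigma=\{v:\|v-v_0\|_*^2\le1/2\}$ has at most $2/q$ elements.

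Jensen's inequality and (4) give
$$\exp\Big(\frac{KN}2\int\psi\,d\nu\Big)\le\frac{Q(KN/2)}{Q(KN)}\le\Lambda.$$
A sum $X$ of $j$ offset increments therefore satisfies
$$\mathbb E\|X\|_*^2=\int\big(1-(1-\psi)^j\big)\,d\nu\le\frac{2j\log\Lambda}{KN}.$$
Split $v_t-v_0$ according to the index ranges $[2^k,2^{k+1})$. By (3) and $\gamma<1/2$,
$$\mathbb E\big[\|v_t-v_0\|_*;\,\mathcal S_t\big]\le\sum_{2^k\le t}p_{2^k-1}\sqrt{\frac{2^{k+1}\log\Lambda}{KN}}=O\Big(p\sqrt{\frac{\log K}K}\Big).$$
Markov's inequality completes part (a).

*Part (b).* By (S1) and the definition of $g$, with $\mathbb P$-probability at least $1/(2K)$ a strand of $m$ blocks has reach at most $g$ and span in $(R(N/K^4),R^+)$. If its $y$-displacement is positive, reversal makes the displacement negative and decreases the reach. So with probability at least $1/(4K)$ it has these properties and nonpositive $y$-displacement.

For two independent Kesten walks, the first $\lceil2\Lambda\rceil$ groups of $m$ blocks all obey the size bound and have these properties on the first strand with probability at least $(\zeta^m/(4K))^{\lceil2\Lambda\rceil}\ge c$. On this event that strand has reach at most $g$ and, by (4), span at least $2R^+$. Stopping it at $a$ overshoots by less than $R^+$. ∎
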